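\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[left=3cm,top=3.5cm,right=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\pdim}{dim_P}
\DeclareMathOperator{\lbdim}{\underline{\dim}_B}
\DeclareMathOperator{\supp}{supp}

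\title[Packing dimension of distance sets]{The sharp packing dimension bound for planar distance sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the distance set of a planar Borel set of Hausdorff dimension $s\le 1$ has packing dimension at least $s$. This is sharp for every $s$, and no regularity is assumed. For $s\le 5/6$ we obtain the same sharp bound for pinned distance sets. We also show that the lower box-counting dimension of the distance set is at least $s/(2-s)$. The proof combines the Furstenberg set estimate of Ren and Wang with a version, for sparse sets of directions, of the descent argument in the recent solution of Falconer's conjecture.
\end{abstract}

\maketitle

\section{Introduction}

For $A\subset\R^2$ and $y\in\R^2$, write $\Delta(A)=\{|x-x'|:x,x'\in A\}$ and $\Delta_y(A)=\{|x-y|:x\in A\}$. In its dimension form, the planar distance set problem asks whether every Borel set satisfies
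\begin{equation}\label{eq:conj}
\hdim\Delta(A)\ge\min\{\hdim A,1\}.
\end{equation}
This is the continuous counterpart of the distinct distances theorem of Guth and Katz \cite{GK}.

The range $\hdim A>1$ goes back to Falconer \cite{Fa85}. Under this assumption Shmerkin \cite{Sh}, combining \cite{KS} and \cite{GIOW}, obtained the lower bounds $40/57$ for $\Delta(A)$ and $29/42$ for pinned distance sets. Recently OpenAI \cite{OAI} released a proof that $\Delta(A)$ has positive length in this range; see \cite{ILLLR,BIY} for other accounts.

Much less is known when $s=\hdim A<1$, where the problem is of sum-product type. Shmerkin and Wang \cite{SW} proved the lower bound $(s-2+\sqrt{4+s^2})/2$. After work of Fiedler and Stull \cite{FS24}, this was raised to $3s/4$ by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS}. These bounds hold for pinned distance sets too. Sharp estimates have required additional structure, such as equal Hausdorff and packing dimensions \cite{SW} or a spread-out set of pins \cite{CSWZ}. The packing dimension $\pdim$ of distance sets was studied in \cite{Or,KS,FS23} for sets of dimension at least $1$. For general sets with $s<1$ we know of no bound in the literature above $3s/4$, even for the upper box-counting dimension of $\Delta(A)$.

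We prove \eqref{eq:conj} in the whole range, with packing dimension on the left-hand side.

\begin{theorem}\label{thm:main}
Every Borel set $A\subset\R^2$ satisfies
\[
\pdim\Delta(A)\ge\min\{\hdim A,1\}.
\]
\end{theorem}

Up to dimension $5/6$ a single pin suffices.

\begin{theorem}\label{thm:pinned}
Let $0<s\le 5/6$ and let $A\subset\R^2$ be a Borel set with $\mathcal H^s(A)>0$. Then there is $y\in A$ such that
\[
\pdim\Delta_y(A)\ge s.
\]
This holds for $\mu$-almost every $y$, whenever $\mu$ is a probability measure with compact support in $A$ and $\mu(B(x,r))\lesssim r^s$.
\end{theorem}

Both theorems are sharp. Let $S\subset\mathbb N$ have density $s$ and consist of blocks whose lengths tend to infinity. Let $B\subset[0,1]$ be the set of numbers whose binary digits vanish outside $S$. Then $\hdim B=s$, and $B-B$ has box-counting dimension $s$. So $A=\{e^{i\alpha}:\alpha\in B\}$ satisfies $\pdim\Delta(A)=\hdim A=s$, although no three of its points are collinear.

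Packing dimension detects only a sequence of scales. We do not prove \eqref{eq:conj} itself, nor a sharp pinned bound for $s>5/6$. At \emph{all} small scales our method gives the following, which exceeds $3s/4$ when $s>2/3$.

\begin{theorem}\label{thm:box}
If $A\subset\R^2$ is a Borel set with $\hdim A=s\le1$, then $\lbdim\Delta(A)\ge s/(2-s)$.
\end{theorem}

Here is an outline of the proofs. Following Keleti and Shmerkin \cite{KS}, we describe a Frostman measure by a Lipschitz function $F$, where $F(t)$ is its entropy at scale $\de^t$, and estimate the entropy $h(t)$ of the distance one block of scales at a time. By the radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW}, the directions spanned by the measure have dimension at least $s$. We use two kinds of blocks $[u,v]$.

If $v\le2u$, the distance can be linearized, as in \cite{Or,KS}, and the theorem of Ren and Wang \cite{RW} applies. Roughly, $h(t)-st$ loses all of a fall in $F(t)-st$ and gains half of a rise. The gain stops at slope $2-s$, since $h$ cannot have slope larger than $1$.

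The second kind of block removes this obstruction. If $F(t)-F(u)\ge(2-s)(t-u)$ on $[u,v]$, we show that $h(v)-h(u)=v-u$, however long the block is (Proposition \ref{prop:full}). Here we borrow the scheme of \cite{OAI}, as presented in \cite{ILLLR}: the interval of scales is shortened from either end, towards a minimum of the branching function, and good directions are recorded only at such minima. For well spaced sets, an argument of this type is due to Guth, Solomon and Wang \cite{GSW}. Our setting differs in that the two sets are tiny compared with their distance, and the available directions form a set of dimension $s<1$. Our proof uses entropy and an incidence bound in place of the Mattila integral, and does not rely on any result of \cite{OAI,ILLLR}.

With these two estimates, half of every rise is lost, but successive rises can be placed at scales that differ by a factor of at least $2$. These two factors of $2$ cancel exactly (Proposition \ref{prop:comb}), and this produces the sharp exponent.

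Section \ref{sec:notation} fixes notation, and Section \ref{sec:config} contains the discretization and the projection estimates. The combinatorial argument is in Section \ref{sec:comb}. Long blocks are treated in Section \ref{sec:highlow}, and the theorems are deduced in Section \ref{sec:proofs}.

\section{Notation}\label{sec:notation}

As usual, $a\lesssim b$ means $a=O(b)$. Logarithms are to base $2$, and $e^\perp$ is the rotation of the vector $e$ by a right angle. For a function $F$ we write $F[a,b]=F(b)-F(a)$. An $s$-Frostman measure is a probability measure with $\mu(B(x,r))\lesssim r^s$.

We work along a sequence of scales $\de=\de_n$ with $\de^{1/n}\in\{1/2,1/4,\dots\}$. Sets and random variables depend on $n$, which we omit from the notation. Real parameters such as $a,t,\e$ do not depend on $n$. All limits in $n$ are taken along a fixed non-principal ultrafilter, and ``for large $n$'' refers to this ultrafilter. The \emph{exponent} of a sequence of numbers $N$ is $\lim\log N/\log(1/\de)$. We write $N\lessapprox N'$ if $N/N'$ has exponent at most $0$, and $N\approx N'$ if also $N'\lessapprox N$. When the quantities depend on an outcome, or on an element of a set, the bound is required to be uniform.

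For $z\in\R^k$ and $a\ge0$, we let $z_a$ be the dyadic cube of side $\de^{\lfloor na\rfloor/n}\approx\de^a$ containing $z$. We call it a cube of \emph{depth} $a$.

All our random variables take $\de^{-O(1)}$ values, where a \emph{value} always has positive probability. We write
\[
\bH(W)=\lim\frac{H(W)}{\log(1/\de)}
\]
for the normalized Shannon entropy, and likewise for conditional entropy. We say that $W$ \emph{determines} $W'$ if each value of $W$ occurs with $\lessapprox1$ values of $W'$. In that case $\bH(W'|W)=0$. We call $W$ \emph{uniform} if each of its values has probability $\approx\de^{\bH(W)}$. The following facts are immediate, and will be used without comment.
\begin{itemize}
\item If $W$ and $(W,W')$ are uniform, then each value of $W$ occurs with $\approx\de^{-\bH(W'|W)}$ values of $W'$, and $W'$ is uniform conditionally on that value.
\item Conditioning on an event of probability $\gtrapprox1$ does not change the entropy $\bH$ of a uniform variable.
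\end{itemize}
The next lemma is a standard pigeonholing.

\begin{lemma}\label{lem:uniform}
Let $k\le\log\log(1/\de)$, and let $W_1,\dots,W_k$ take at most $\de^{-k}$ values each. There is an event of probability $\gtrapprox1$, conditionally on which all the $W_i$ are uniform.
\end{lemma}
\begin{proof}
Discard the outcomes for which some $W_i$ takes a value of probability less than $\de^{k+1}$. Pigeonholing gives numbers $p_i$ and an event of probability $p\ge\frac12((k+2)\log(1/\de))^{-k}\gtrapprox1$, on which $W_i$ only takes values of probability in $(p_i/2,p_i]$. As long as some value of some $W_i$ has positive remaining mass less than $pp_i/(4k)$, delete it from the event. At most $2/p_i$ values of $W_i$ are deleted, so mass at least $p/2$ survives. Each surviving value of $W_i$ has mass $\approx p_i$.
\end{proof}

\section{Configurations and the Ren--Wang estimate}\label{sec:config}

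From now on $s\in(0,1)$ is fixed and $\kappa=1-s$.

\subsection{Configurations}

Let $(X,Y)$ be a random pair of distinct points of $\de\mathbb Z^2\cap[0,1)^2$. Put
\[
d=|X-Y|,\qquad\theta=(X-Y)/d.
\]
Fix a unit vector in each dyadic square that meets the unit circle. Let $Z\in\{X,Y\}$ and $0\le a\le b\le1$. Let $e$ be the chosen vector in $\theta_{b-a}$, and let $e^*$ be either $e$ or $e^\perp$. For each of these four choices of $(Z,e^*)$ we define
\[
\Lambda_{a,b}=\big(Z_a,\ \theta_{b-a},\ \langle Z,e^*\rangle_b\big).
\]
This variable records the $\de^a\times\de^b$ rectangle through $Z$ perpendicular, or parallel, to $\theta$. The variables $X_a,Y_a,d_a,\theta_a,\Lambda_{a,b}$ are called \emph{basic}. For each $n$ there are only $O(n^3)$ of them.

\begin{definition}
The pair $(X,Y)$ is a \emph{configuration} with \emph{branching function} $F$ if $d\approx1$, all tuples of basic variables are uniform, and for all $a\in[0,1]$:
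\begin{enumerate}[(i)]
\item $\bH(X_a)=\bH(Y_a)=F(a)\ge sa$, and $\bH(X,Y)=2F(1)$;
\item $\bH(\theta_a|X)\ge sa$ and $\bH(\theta_a|Y)\ge sa$.
\end{enumerate}
\end{definition}

The function $F$ is non-decreasing and $2$-Lipschitz, with $F(0)=0$. By (i), the normalized mutual information of $X$ and $Y$ vanishes. In particular $\bH(X_b|X_a,Y)=\bH(Y_b|Y_a,X)=F[a,b]$. We put
\begin{equation}\label{eq:phi}
\phi(t)=F(t)-(2-s)t=F(t)-(1+\kappa)t.
\end{equation}

Condition (ii) will come from the following theorem.

\begin{theorem}[{\cite[Section 2]{OSW}}]\label{thm:OSW}
Let $\mu_1,\mu_2$ be $s$-Frostman measures in the plane with disjoint compact supports, giving zero mass to lines. For all $\sigma\in(0,s)$ and $\e>0$ there are $K<\infty$ and a Borel set $G$ with $(\mu_1\times\mu_2)(G)\ge1-\e$, such that
\[
\mu_2\{y\in T:(x,y)\in G\}\le Kr^\sigma
\]
for all $x$, all $r>0$ and all $r$-tubes $T$ containing $x$.
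\end{theorem}

The hypothesis in \cite{OSW} is that tubes of some fixed width have small mass. By compactness, this holds when lines have zero mass.

\begin{prop}\label{prop:config}
Let $\mu$ be an $s$-Frostman measure on $[0,1)^2$ giving zero mass to lines, and let $E_k$ be Borel sets with $(\mu\times\mu)(E_k)\to1$. If each $\de_n$ is small enough in terms of $n$, there are $k=k_n\lessapprox1$ and a Borel set $\Omega\subset E_k$ with $(\mu\times\mu)(\Omega)\gtrapprox1$ such that the following holds. Draw $(x,y)$ from $\mu\times\mu$ conditioned on $\Omega$, and let $X,Y$ be the lower left corners of the $\de$-squares containing $x,y$. Then $(X,Y)$ is a configuration, and these squares have $\mu$-mass $\approx\de^{F(1)}$.
\end{prop}
\begin{proof}
Let $c_n=\frac12(3n+1)^{-n}$. All but an arbitrarily small part of $\mu\times\mu$ is carried by finitely many products of separated squares. Apply Theorem \ref{thm:OSW} to these, in both orders, with $\sigma=s-s/(2n)$. We obtain $k_n$, $K_n$ and a set $G\subset E_{k_n}$ of measure at least $1-c_n^2/2$, on which $|x-y|\ge1/K_n$, and which satisfies the tube estimate in both variables with constant $K_n$. None of this depends on $\de$, so we may assume that $k_n,K_n,1/c_n\le\de^{-1/n}$.

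The $\de$-squares of mass less than $\de^3$ have total mass at most $\de$. Classify the remaining points $x$ by the integers $\lfloor n\log\mu(x_{j/n})/\log\de\rfloor$, $1\le j\le n$. Some class $B$ has $\mu(B)\ge c_n$, and then $G\cap(B\times B)$ has measure at least $c_n^2/2$. Let $\Omega$ be the subset of it given by Lemma \ref{lem:uniform}, applied to all tuples of basic variables.

There is a function $F$ with $\mu(x_a)\approx\de^{F(a)}$ for $x\in B$, and $F(a)\ge sa$ by the Frostman condition. Each of $X_a$ and $Y_a$ has $\lessapprox\de^{-F(a)}$ values, all of probability $\lessapprox\de^{F(a)}$. The values of $(X,Y)$ have probability $\lessapprox\de^{2F(1)}$. This gives (i). By the tube estimate, the values of $(X,\theta_a)$ and of $(Y,\theta_a)$ have probability $\lessapprox\de^{F(1)+sa}$. This gives (ii).
\end{proof}

\subsection{Projection estimates}

A finite family is a $(\rho,\sigma,K)$-set if every ball of radius $r\ge\rho$ contains a proportion at most $Kr^\sigma$ of it. We state the theorem of Ren and Wang, which builds on \cite{OS}, for lines rather than dyadic tubes. Let
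\[
\gamma(\sigma)=\min\{\sigma,(\sigma+s)/2,1\}.
\]

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Given $\sigma\in(0,2]$ and $\e>0$, there is $\eta>0$ such that the following holds for small dyadic $\rho$. Take a $(\rho,\sigma,\rho^{-\eta})$-set of dyadic $\rho$-squares in $[0,1)^2$. For each square, take a $\rho$-separated $(\rho,s,\rho^{-\eta})$-set of $M$ lines meeting it. Then the family of all these lines has $\rho$-covering number at least $M\rho^{\e-\gamma(\sigma)}$.
\end{theorem}

Fix a configuration. For any of the four choices in the definition of $\Lambda_{a,b}$, let
\[
\Pi(a,b)=F[a,b]-\bH(Z_b|\Lambda_{a,b})\ge0.
\]

\begin{lemma}\label{lem:proj}
For $0\le a<b\le1$ there are $a\le x\le y\le b$ such that
\begin{equation}\label{eq:proj}
\begin{split}
\Pi(a,b)&\ge F[a,x]+\tfrac12\big(F[x,y]+s(y-x)\big)+(b-y)\\
&=(b-a)+\kappa(x-a)+\tfrac12\big(\phi(x)+\phi(y)\big)-\phi(a).
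\end{split}
\end{equation}
In particular,
\begin{equation}\label{eq:proj2}
\Pi(a,b)\ge\tfrac12F[a,b]\quad\text{and}\quad\Pi(a,b)\ge(b-a)-\phi(a)+\min_{[a,b]}\phi.
\end{equation}
\end{lemma}
\begin{proof}
Suppose first that $F[a,c]\ge\sigma(c-a)$ for all $c\in[a,b]$, where $\sigma>0$. Fix a value of $Z_a$, rescale it to the unit square, and let $\rho\approx\de^{b-a}$. By uniformity, for every $\eta>0$ and large $n$, the values of $Z_b$ inside it form a $(\rho,\sigma,\rho^{-\eta})$-set. Each of them occurs with $\approx\de^{-\bH(\theta_{b-a}|Z_b)}$ values of $\theta_{b-a}$. These form a $(\rho,s,\rho^{-\eta})$-set, because $\bH(\theta_c|Z_b)\ge sc$. Apply Theorem \ref{thm:RW} to the corresponding lines with normals $e^*$, after trimming the families to a common size. Each value of $\Lambda_{a,b}$ accounts for $\lessapprox1$ balls of radius $\rho$ in the space of lines, so
\[
\bH(\Lambda_{a,b}|Z_a)\ge\bH(\theta_{b-a}|Z_b)+\gamma(\sigma)(b-a).
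\]
Also $\bH(Z_b,\Lambda_{a,b}|Z_a)=F[a,b]+\bH(\theta_{b-a}|Z_b)$. Subtracting, we get
\begin{equation}\label{eq:frostman-block}
\Pi(a,b)\ge\gamma(\sigma)(b-a).
\end{equation}
This is trivially true for $\sigma=0$ as well.

Next let $a\le c\le b$. Then $\Lambda_{a,b}$ determines $\Lambda_{a,c}$, and $(\Lambda_{a,b},Z_c)$ determines $\Lambda_{c,b}$. The chain rule gives $\Pi(a,b)\ge\Pi(a,c)+\Pi(c,b)$.

For general $F$, take a partition $0=\sigma_0<\dots<\sigma_m=2$ of mesh at most $\e$ that contains $s$ and $2-s$. Let $z_i$ be the largest minimizer of $F(z)-\sigma_iz$ on $[a,b]$. The $z_i$ are non-decreasing, $F[a,z_0]=0$ and $z_m=b$. On $[z_i,z_{i+1}]$ we may apply \eqref{eq:frostman-block} with $\sigma=\sigma_i$, and $F[z_i,z_{i+1}]\le(\sigma_i+\e)(z_{i+1}-z_i)$. Let $x$ and $y$ be the points $z_i$ for $\sigma_i=s$ and $\sigma_i=2-s$. Summing over $i$ and letting $\e\to0$ gives \eqref{eq:proj}. Its first line implies the first bound in \eqref{eq:proj2}, since $F$ is $2$-Lipschitz. Its second line implies the second bound.
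\end{proof}

\begin{lemma}\label{lem:linear}
If $0<u<v\le\min\{2u,1\}$, then $\bH(d_v|X_u,Y)\ge\Pi(u,v)$, where $\Pi$ is defined with $Z=X$ and $e^*=e$.
\end{lemma}
\begin{proof}
The pair $(X_u,Y)$ determines $\theta_{v-u}$. On the square $X_u$, the function $|\cdot-Y|$ equals $\langle\cdot,e\rangle$ plus a constant, up to an error $\lessapprox\de^v$. So $(X_u,Y,d_v)$ determines $\Lambda_{u,v}$, and
\[
\bH(d_v|X_u,Y)\ge\bH(X_v|X_u,Y)-\bH(X_v|X_u,Y,d_v)\ge\Pi(u,v).\qedhere
\]
\end{proof}

We also need an $L^2$ form of the second bound in \eqref{eq:proj2}. For $Z\in\{X,Y\}$, let $\cE^Z_{a,b}$ be the number of pairs of values of $Z_b$, inside the square $Z_a$, whose centers $p,p'$ satisfy $|\langle p-p',\theta\rangle|\le\de^{\lfloor nb\rfloor/n}$. This is a random variable.

\begin{lemma}\label{lem:energy}
For large $n$ there is an event of probability at least $1/2$ on which, for all $a<b$ and both choices of $Z$, the exponent of $\cE^Z_{a,b}$ is at most
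\begin{equation}\label{eq:energy}
2F[a,b]-(b-a)+\phi(a)-\min_{[a,b]}\phi.
\end{equation}
\end{lemma}
\begin{proof}
We use Falconer's argument from \cite{Fa82}. Let $m$ be a measure on the unit square, and let $\nu$ be a probability measure on the circle with $\nu(B(e,r))\le Kr^s$. We have $|\widehat m|^2\lesssim|\widehat m|^2*|\widehat\chi|$, where $\chi$ is a bump function equal to $1$ on the square. The image of $dr\,d\nu(e)$ under $(r,e)\mapsto re$ gives mass $\lesssim K(1+|\xi|)^{-s}$ to $B(\xi,1)$. Hence the orthogonal projections $\pi_em$ satisfy
\[
\int\|\pi_em\|_2^2\,d\nu(e)\lesssim K\int|\widehat m(\xi)|^2|\xi|^{-s}\,d\xi\lesssim K\iint\frac{dm(x)\,dm(x')}{|x-x'|^{2-s}}.
\]
Fix a value of $Z_a$ and rescale it to the unit square. Let $m$ be normalized Lebesgue measure on the union of the values of $Z_b$ inside it. By uniformity, the last integral has exponent at most $\phi(a)-\min_{[a,b]}\phi$. Let $\nu$ be the conditional law of $\theta$, smoothed at scale $\de$. Then we may take $K\lessapprox1$. Since
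\[
\cE^Z_{a,b}\lessapprox\de^{b-a-2F[a,b]}\|\pi_em\|_2^2\qquad\text{whenever }|e-\theta|\le\de,
\]
the conditional mean of $\cE^Z_{a,b}$ has exponent at most \eqref{eq:energy}. There are $O(n^2)$ distinct variables $\cE^Z_{a,b}$. By Markov's inequality, we may take the event that none of them exceeds $n^4$ times its conditional mean.
\end{proof}

\section{Combinatorics of Lipschitz functions}\label{sec:comb}

In this section $F:[0,1]\to\R$ is any non-decreasing $2$-Lipschitz function with $F(0)=0$ and $F(t)\ge st$, and $\phi$ is given by \eqref{eq:phi}. An interval $[u,v]\subset(0,1]$ is called \emph{steep} if $\phi\ge\phi(u)$ on $[u,v]$. Define
\[
r(t)=\kappa t+\tfrac12\min_{[0,t]}\phi,\qquad
\cK=\big\{t:\phi(t)=\min_{[0,t]}\phi\big\}.
\]
Then $0\le r(t)\le\kappa t$ and $-s/2\le r'\le\kappa$. The set $\cK$ is closed and contains $0$, and $r$ has slope $\kappa$ on each component of its complement.

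\begin{prop}\label{prop:comb}
Let $R\ge R_0:=(2-s)/(2-2s)$. Let $h:[0,1]\to\R$ be $1$-Lipschitz with $h(0)=0$, and put $\psi(t)=h(t)-st$. Assume that:
\begin{enumerate}[(a)]
\item $h(t)\ge st/2$ for all $t$;
\item if $u\in\cK$ and $u<v\le\min\{2u,1\}$, then
\[
\psi[u,v]\ge r(v)+\min_{[u,v]}r-2r(u);
\]
\item if $[u,v]$ is steep and $v\le Ru$, then $h[u,v]=v-u$.
\end{enumerate}
Then $\sup_{t\in(0,1]}h(t)/t\ge s$. If $R=\infty$, then also $h(1)\ge s/(2-s)$.
\end{prop}
\begin{proof}
We start with an observation. If $\cK\cap(0,t_0]=\varnothing$, then $\phi>0$ on $(0,t_0]$. Minimizing $\phi$ over $[\e,t_0]$ and letting $\e\to0$, we find steep intervals $[u,t_0]$ with $u$ arbitrarily small.

Suppose that $\psi(t)\le-\beta t$ for all $t$, where $\beta>0$. Then no interval $[u,R_0u]$ is steep, since (a) and (c) would give
\[
h(R_0u)\ge su/2+(R_0-1)u=sR_0u.
\]
Hence $\cK$ accumulates at $0$, and $\cK$ meets $(x,R_0x]$ for every small positive $x\in\cK$. Let $D=2r-\psi$, so that
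\begin{equation}\label{eq:D}
2r(t)+\beta t\le D(t)\le2t.
\end{equation}
Given a small positive $u\in\cK$, we move to a point $v\in\cK$ in one of two ways.

\emph{Falling move.} Suppose that $\min_{[u,2u]}r<r(u)$, and let $v$ be a minimizer. Then $v\in\cK$, because $r$ is strictly increasing near any point outside $\cK$. By (b), $D(v)\le D(u)$.

\emph{Rising move.} Suppose that $r\ge r(u)$ on $[u,2u]$. Let $x=\max(\cK\cap[u,2u])$ and $v=\min(\cK\cap[2u,1])$. By (b), $\psi[u,x]\ge r[u,x]$. If $x<v$, then $[x,v]$ is steep and $v\le R_0x$, so (c) gives $\psi[x,v]=\kappa(v-x)=r[x,v]$. Therefore
\[
D(v)-r(v)\le D(u)-r(u)\le D(u).
\]
By \eqref{eq:D}, the left-hand side is at least $(D(v)+\beta v)/2$. Since $v\ge2u$, we get
\[
\frac{D(v)}v\le\frac{2D(u)}v-\beta\le\frac{D(u)}u-\beta.
\]

Neither move increases $D(t)/t$. Two consecutive falling moves from $u$ end beyond $2u$, so they at least halve $D(t)/t$, which is at least $\beta$. Thus, in at most two moves, we reach $v\in\cK\cap[u,4R_0u]$ with $D(v)/v\le D(u)/u-\beta/2$. This is impossible, because the lower limit of $D(t)/t$ as $t\to0$ within $\cK$ is finite by \eqref{eq:D}. The first claim follows.

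Now let $R=\infty$. By (c) and the initial observation, $\psi'=\kappa=r'$ outside $\cK$. By (b), $\psi'\ge r'+\min\{r',0\}$ almost everywhere on $\cK$. So almost everywhere
\[
h'\ge s+r'+\min\{r',0\}\ge\frac{s+2r'}{2-s}.
\]
The last inequality holds by concavity, as it is an equality for $r'=-s/2$ and for $r'=\kappa$. Integrate, and use $r(1)\ge0$.
\end{proof}

\section{The high-low estimate and some consequences}\label{sec:highlow}

In this section we verify hypothesis (c) of Proposition \ref{prop:comb} for the entropy of the distance.

\subsection{A local entropy inequality}

We begin with a simple instance of the high-low method of \cite{GSW}.

\begin{lemma}\label{lem:highlow}
Let $k\in\{1,2\}$, $\rho\in(0,1)$ and $K,M\ge1$. Let $\cA,\cB$ be finite subsets of $\rho\mathbb Z^{k+1}\cap([-M,M]^k\times\R)$. Let $I(\lambda)$ be the number of pairs $(\xi,\sigma)\in\cA$, $(\omega,\tau)\in\cB$ with $|\sigma+\tau+\xi\cdot\omega|\le\lambda$. Then
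\[
I(M\rho)\lesssim K^{-1}I(20KM\rho)+M^2(K/\rho)^{k/2}(|\cA||\cB|)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $f,g$ be the indicators of $\cA+[0,\rho)^{k+1}$ and $\cB+[0,\rho)^{k+1}$. Put $\lambda=10M\rho$ and $\chi=\mathbf 1_{[-\lambda,\lambda]}-K^{-1}\mathbf 1_{[-K\lambda,K\lambda]}$, and define
\[
Tf(\omega,\tau)=\int f(\xi,\sigma)\,\chi(\sigma+\tau+\xi\cdot\omega)\,d\xi\,d\sigma.
\]
Then $\langle Tf,g\rangle\ge\rho^{2k+2}\big(I(M\rho)-K^{-1}I(20KM\rho)\big)$. The Fourier transform of $Tf$ in $\tau$ is $\widehat\chi(\zeta)\widehat f(-\zeta\omega,-\zeta)$. Since $\chi$ has mean zero, $|\widehat\chi(\zeta)|\lesssim\lambda\min\{1,K\lambda|\zeta|\}$. By Plancherel's theorem,
\[
\|Tf\|_2^2\le\sup_\zeta\frac{|\widehat\chi(\zeta)|^2}{|\zeta|^k}\,\|f\|_2^2\lesssim\lambda^2(K\lambda)^k\|f\|_2^2.
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We apply this in the following setting. Let $k\in\{1,2\}$, $a\ge0$ and $\e,\eta>0$, and suppose that
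\begin{equation}\label{eq:params}
t=w+c+\e,\qquad b\le w,\qquad 2w\ge t+a,\qquad b+2c\ge t.
\end{equation}
These relations imply $c\ge\e$, $b\ge a+2\e$, $b+c\ge w+\e$ and $w-a\ge c+\e$.

Let $L,L'$ be random variables. The value of $L$ specifies points $x^1,\dots,x^k$ and a real number $\sigma$. The value of $L'$ specifies points $y^1,\dots,y^k$ and a real number $\tau$. Put
\[
\Phi(L,L')=\sum_{i=1}^k(-1)^{i-1}|x^i-y^i|+\sigma+\tau,
\]
and assume that $|x^i-y^i|\approx\de^a$ and $|\Phi(L,L')|\lessapprox\de^t$ for all outcomes. Let $\theta^i$ be the direction of $x^i-y^i$, let $\Theta=(\theta^i)_{i\le k}$, and let $e^i$ be the chosen unit vector in $\theta^i_c$. The \emph{cell} is the random variable
\[
\cC=\big(x^i_b,\ \theta^i_c,\ \langle x^i,(e^i)^\perp\rangle_w\big)_{i\le k}.
\]
It confines $x^i$ to a $\de^b\times\de^w$ rectangle pointing towards $y^i$. Since $b+c\ge w$ and $w-a\ge c$,
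\begin{equation}\label{eq:cell-det}
\text{each of }(L,\Theta_c)\text{ and }\big(L',\Theta_{w-a},(x^i_b)_{i\le k}\big)\text{ determines }\cC.
\end{equation}

Fix a value of $\cC$ and drop the index $i$. Let $x_0$ be a fixed point occurring as $x$ with this cell. Let $x$ and $y$ be any points that occur with the cell, not necessarily with each other. Put $\xi=x-x_0$, and let $\omega$ be the direction of $x_0-y$. The rectangle subtends an angle $\lessapprox\de^{w-a}$ at $y$, so
\begin{equation}\label{eq:cell-dir}
\Big|\frac{x-y}{|x-y|}-\omega\Big|\lessapprox\de^{w-a},\qquad|\omega-e|\lessapprox\de^c.
\end{equation}
We have $|x-y|=|x_0-y|+\langle\xi,\omega\rangle$ up to an error $\lessapprox\de^{2w-a}$, and $|\langle\xi,e\rangle|\,(1-\langle\omega,e\rangle)\lessapprox\de^{b+2c}$. So, up to an error $\lessapprox\de^t$,
\begin{equation}\label{eq:expansion}
|x-y|=|x_0-y|+\langle\xi,e\rangle+\langle\xi,e^\perp\rangle\langle\omega,e^\perp\rangle.
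\end{equation}
Let $p$ and $q$ be the following vectors, rounded to the grid $\de^\e\mathbb Z^{k+1}$, where $\pm$ stands for $(-1)^{i-1}$:
\begin{align*}
p&=\Big(\big(\pm\de^{-w}\langle\xi^i,(e^i)^\perp\rangle\big)_{i\le k},\ \de^{-w-c}\big(\sigma+\textstyle\sum_i\pm\langle\xi^i,e^i\rangle\big)\Big),\\
q&=\Big(\big(\de^{-c}\langle\omega^i,(e^i)^\perp\rangle\big)_{i\le k},\ \de^{-w-c}\big(\tau+\textstyle\sum_i\pm|x_0^i-y^i|\big)\Big).
\end{align*}
Thus $p$ is a function of $(L,\cC)$, and $q$ is a function of $(L',\cC)$. Their first $k$ coordinates are $\lessapprox1$. By \eqref{eq:expansion}, the incidence form of Lemma \ref{lem:highlow} at $(p,q)$ equals $\de^{-w-c}\Phi$, up to an error $\lessapprox\de^\e$.

A value $\ell$ of $L$ and a value $\ell'$ of $L'$ are called \emph{nearly incident} if they occur with a common value of $\cC$ and $|\Phi(\ell,\ell')|\le\de^{t-\eta}$.

\begin{lemma}\label{lem:local}
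Suppose that all tuples formed from $L,L',\cC,p,q$ are uniform, and that the number of nearly incident pairs has exponent less than $\bH(L,L')+\eta$. Then
\[
\bH(\Theta_{c+\e}|L,\cC)+\bH(\Theta_{w+\e-a}|L',\cC)\le k(\e+\eta).
\]
\end{lemma}
\begin{proof}
Choose $\eta'\in(0,\eta)$ such that the exponent is less than $\bH(L,L')+\eta'$. In each cell, apply Lemma \ref{lem:highlow} to the sets of values of $p$ and $q$, with $\rho=\de^\e$ and $K=\de^{-\eta'}$. We take $M\approx1$ so large that $I(M\rho)$ counts every pair $(p,q)$ that occurs. Then $I(M\rho)\gtrapprox\de^{-\bH(p,q|\cC)}$.

Let $m=\bH(L|\cC,p)+\bH(L'|\cC,q)$. A pair counted by $I(20KM\rho)$ gives rise to $\gtrapprox\de^{-m}$ nearly incident pairs. By \eqref{eq:cell-dir}, a nearly incident pair arises in $\lessapprox1$ cells. Also $\bH(L,L')\le\bH(\cC,p,q)+m$. It follows that the average of $I(20KM\rho)$ over the cells has exponent less than $\bH(p,q|\cC)+\eta'$.

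In a cell where $I(20KM\rho)$ is at most its average, the first term in Lemma \ref{lem:highlow} is therefore negligible. The second term gives
\[
2\bH(p,q|\cC)\le k(\e+\eta)+\bH(p|\cC)+\bH(q|\cC).
\]
Hence
\[
\bH(q|L,\cC)+\bH(p|L',\cC)\le\bH(q|p,\cC)+\bH(p|q,\cC)\le k(\e+\eta).
\]

By \eqref{eq:cell-dir}, $(\cC,q)$ determines $\Theta_{c+\e}$. Finally, the angle between $\theta$ and $\omega$ has tangent $\langle\xi,\omega^\perp\rangle/(|x_0-y|+\langle\xi,\omega\rangle)$. Given $(L',\cC,p)$, the numerator is $\lessapprox\de^w$ and is known up to $\lessapprox\de^{w+\e}$, and the denominator is known up to $\lessapprox\de^b$. So $(L',\cC,p)$ determines $\Theta_{w+\e-a}$.
\end{proof}

\subsection{Pinned distances on steep intervals}

For the rest of this section $(X,Y)$ is a configuration.

\begin{prop}\label{prop:pinned}
If $s\le5/6$ and $[u,v]$ is steep with $v\le7u/2$, then $\bH(d_v|X_u,Y)=v-u$.
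\end{prop}
\begin{proof}
The function $g(t)=\bH(d_t|X_u,Y)$ is $1$-Lipschitz, and $g(u)=0$. Suppose that $g(v)<v-u$, and let $t\in[u,v]$ be the first point with $t-g(t)=v-g(v)$. Then $g(t)<t-u$, and $g[t-\eta,t]<\eta$ for all small $\eta>0$. By Lemma \ref{lem:linear} and \eqref{eq:proj2}, $t>2u$.

Condition on a value of $X_u$, and let $\Gamma=(Y,d_t)$. We use Lemma \ref{lem:local} with $k=1$, $a=0$ and $\{L,L'\}=\{X,\Gamma\}$, where $\Phi$ is $|X-Y|$ minus the left endpoint of $d_t$. The number of nearly incident pairs has exponent at most
\[
\bH(X)+\bH(Y)+g[t-\eta,t]<\bH(X,\Gamma)+\eta.
\]
For fixed $\e$ we apply the lemma finitely many times. So Lemma \ref{lem:uniform} provides the required uniformity, without changing the entropy of any tuple of basic variables.

Let $m^*=\min\{t-u,(t+u)/2\}$ and $B(m)=\bH(\theta_{t-m}|\Gamma,\theta_{t-m-\e})\le\e$. If $\e\le m\le t/2-\e$, take $L=X$, $c=m$ and $b=w=t-m-\e$. Since $(\Gamma,\theta_w)$ determines $X_w$, the lemma and \eqref{eq:cell-det} give
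\[
B(m)+\bH(\theta_{m+\e}|X,\theta_m)\le\e+\eta.
\]
If $t/2\le m\le m^*-\e$, take $L=\Gamma$, $w=m$, $c=t-m-\e$ and $b=u$. This gives
\[
B(m)+\bH(\theta_{m+\e}|X,Y_u,\theta_m)\le\e+\eta.
\]
Sum over the multiples $m$ of $\e$ in $[0,t-u]$, using only $B(m)\le\e$ where neither case applies. Letting $\eta\to0$ and then $\e\to0$, we obtain, for the original configuration,
\[
\bH(\theta_t|X_u,Y,d_t)+\bH(\theta_u|X)+\bH(\theta_{m^*}|X,Y_u)\le t-u.
\]

The first term equals $\bH(X_t|X_u,Y,d_t)=F[u,t]-g(t)$, which exceeds $\kappa(t-u)$ by steepness. The second term is at least $su$. For the third, note that $(X,Y_u,\theta_{m^*})$ determines $\Lambda_{u,m^*}$ with $Z=Y$ and $e^*=e^\perp$. So this term is at least $\Pi(u,m^*)\ge m^*-u$. Altogether
\[
\min\{t-2u,(t-u)/2\}=m^*-u<s(t-2u).
\]
This is false when $s\le5/6$ and $2u<t\le7u/2$.
\end{proof}

\subsection{All distances on steep intervals}

\begin{prop}\label{prop:full}
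If $[u,v]$ is steep, then $\bH(d_v|X_u,Y_u)=v-u$.
\end{prop}

By Lemma \ref{lem:linear} and \eqref{eq:proj2}, we may assume that $v>2u$. Subtracting a constant from $\phi$, we arrange that
\begin{equation}\label{eq:normalize}
F[u,t]=(1+\kappa)(t-u)+\phi(t),\qquad\phi(t)\ge0\qquad(u\le t\le v).
\end{equation}
Implicit constants may now depend on $u$.

\subsubsection*{Good directions}
Choose a value $(P,Q)$ of $(X_u,Y_u)$ given which the event of Lemma \ref{lem:energy} has probability at least $1/2$. Let $\Omega_0$ be the set of outcomes $(x,y)\in P\times Q$ in that event. Let $\cF$ consist of the pairs $(x,\pm\theta)$ and $(y,\pm\theta)$, where $(x,y)\in\Omega_0$ and $\theta$ is the direction of $x-y$. Let $\cP$ be the set of points appearing in $\cF$. Since $d\approx1$, all directions in $\cF$ are within $\lessapprox\de^u$ of $\pm e_0$, for a single unit vector $e_0$.

We say that $(x,e)$ is \emph{$(z,\ell)$-good} if there is $(\bar x,\bar e)\in\cF$ with $x_z=\bar x_z$ and $|e-\bar e|\lessapprox\de^\ell$. For $u\le b\le z\le v$, put $E=\max\{z-b-\ell,0\}$. We have two counting estimates.

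\begin{enumerate}[(G1)]
\item Fix a unit vector $e$, a ball of radius $\lessapprox\de^b$, and a strip of width $\lessapprox\de^z$ parallel or perpendicular to $e$. Consider the points $x$ in their intersection for which $(x,e)$ is $(z,\ell)$-good. The number of squares $x_z$ has exponent at most
\[
\kappa(z-b)+\phi(z)-\min_{[b,z]}\phi+2E.
\]
\item Let $(x,e)$ and $(y,e)$ be $(b,\ell)$-good. Consider the points $\wt x\in\cP\cap x_b$ and $\wt y\in\cP\cap y_b$ for which $\langle\wt x-\wt y,e\rangle$ lies in a given interval of length $\lessapprox\de^z$. The number of pairs $(\wt x_z,\wt y_z)$ has exponent at most
\[
2F[b,z]-(z-b)+\phi(b)-\min_{[b,z]}\phi+E.
\]
\end{enumerate}

For (G1), the outcomes that witness goodness give $\lessapprox\de^{-2E}$ values of the appropriate variable $\Lambda_{b,z}$. Each of these occurs with $\approx\de^{\Pi(b,z)-F[b,z]}$ squares of depth $z$, and \eqref{eq:proj2} applies. For (G2), the Cauchy--Schwarz inequality reduces us to pairs within a single square whose projections in direction $e$ are $\de^z$-close. In direction $\bar e$ their projections are $\lessapprox\de^{z-E}$ apart. Enlarging the tolerance by a factor $K$ multiplies the number of close pairs by $O(K)$, so Lemma \ref{lem:energy} applies.

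\subsubsection*{Families of quadruples}
Fix $\lambda>0$ much smaller than $u$, and put $\e=\lambda^2$ and $\eta=\lambda^4$. A pair $(z,\ell)$ with $z\in[u+\lambda,v]$ and $\ell\ge0$ is a \emph{valley} if
\[
\phi\ge\phi(z)\quad\text{on }[z-\ell,z]\cap[u+\lambda,v].
\]
Write $\bar a=\max\{a,u\}$. A pair $(a,t)$ is \emph{admissible} if $a\in\{0\}\cup[u,v]$ and $\max\{a+u,\bar a+\lambda\}\le t\le v$.

\begin{definition}\label{def:type}
Let $(a,t)$ be admissible. A set $\cQ$ of quadruples $(x^1,x^2,y^1,y^2)\in\cP^4$ has \emph{type $(a,t)$} if the following hold on $\cQ$, where $\theta^i$ is the direction of $x^i-y^i$:
\begin{enumerate}[(i)]
\item $|x^i-y^i|\approx\de^a$ and $\big||x^1-y^1|-|x^2-y^2|\big|\lessapprox\de^t$;
\item $\theta^1$ and $\theta^2$ are within $\lessapprox\de^u$ of $\pm e_0$;
\item for each valley $(z,\ell)$ with $\ell\le(t-a)/2$ and $z+\ell\le t-\e$, the four pairs $(x^i,\theta^i)$, $(y^i,\theta^i)$ are $(z,\ell)$-good.
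\end{enumerate}
The \emph{size} of $\cQ$ is the exponent of its $\de^t$-covering number. We let $N(a,t)$ be the supremum of the sizes of sets of type $(a,t)$.
\end{definition}

By (ii), the four pairs in (iii) are also $(z,u)$-good for every $z$. We will compare $N(a,t)$ with
\[
T(a,t)=4F[u,t]-(t-u)-a-\kappa(\bar a-u)-m_1(a,t)-m_2(a,t),
\]
where
\[
m_1(a,t)=\min_{[\bar a,\,t-\lambda]}\phi,\qquad m_2(a,t)=\min_{[\bar a+\lambda,\,t]}\phi.
\]

\begin{lemma}\label{lem:descent}
Let $\cQ$ have type $(a,t)$ and size $S$. Then either $S-T(a,t)\le O(\lambda)$, or there is an admissible pair $(a',t')$ with $\Delta:=(t-a)-(t'-a')\ge\eta$ and
\begin{equation}\label{eq:descent}
S-T(a,t)\le N(a',t')-T(a',t')+O(\lambda\Delta).
\end{equation}
\end{lemma}
\begin{proof}
Choose a representative point of $\cP$ in each square of depth $t$ that meets $\cP$. Moving the points of $\cQ$ to their representatives changes directions by $\lessapprox\de^{t-a}$, so it preserves the type. We may thus assume that $\cQ$ consists of representatives.

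Pick a quadruple in $\cQ$ uniformly at random, and write
\[
L=(x^1,x^2),\qquad L'=(y^1,y^2),\qquad\Theta=(\theta^1,\theta^2),\qquad x=x^1.
\]
By Lemma \ref{lem:uniform}, after passing to a subset of the same size, all tuples of the finitely many variables used below are uniform. We arrange the same with $L$ and $L'$ interchanged. Then $S=\bH(L,L')$, and $\bH(L),\bH(L')\le2F[u,t]$.

\smallskip
\emph{Step 1: a direct bound.} Suppose that $u\le b\le w\le t$ and $w\ge a+u$, that $w-b$ and $t-w$ are at most $u+\lambda$, and that $2w-a\ge t-\lambda$. We claim that
\begin{multline}\label{eq:direct}
\bH(L|L',\Theta_{w-a},x_b)\le2F[u,t]-(t-u)-(w-u)-\kappa(b-u)\\
-\min_{[b,w]}\phi-\min_{[w,t]}\phi+O(\lambda).
\end{multline}
The conditioning confines $x^1$ to a strip of width $\lessapprox\de^w$ parallel to $\theta^1$, so (G1) with $\ell=u$ bounds the number of squares $x^1_w$. Each of them contains $\lessapprox\de^{-F[w,t]}$ choices of $x^1$. Once $x^1$ is known, so is $|x^2-y^2|$, up to $\lessapprox\de^t$. Then $x^2$ lies in a ball of radius $\lessapprox\de^w$, and in one of $\lessapprox\de^{-\lambda}$ strips of width $\de^t$ perpendicular to $\theta^2$. So (G1) applies again. The total is
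\[
\Big(\kappa(w-b)+\phi(w)-\min_{[b,w]}\phi\Big)+F[w,t]+\Big(\kappa(t-w)+\phi(t)-\min_{[w,t]}\phi\Big)+O(\lambda).
\]
By \eqref{eq:normalize}, this is the right-hand side of \eqref{eq:direct} minus $\kappa(w-u)$. The claim follows.

If $t-a\le2u+\lambda$, apply \eqref{eq:direct} with $b=\bar a$ and $w=a+u$. Here $L'$ determines $\Theta_u$ and $x_{\bar a}$. Since $\phi$ is $2$-Lipschitz, we get $S\le T(a,t)+O(\lambda)$.

From now on $t-a>2u+\lambda$. Let $z_0$ minimize $\phi$ on $[\bar a+\lambda,t-\lambda]$, and abbreviate $m_i=m_i(a,t)$. Then
\[
m_1=\min_{[\bar a,z_0]}\phi,\qquad m_2=\min_{[z_0,t]}\phi.
\]

\smallskip
\emph{Step 2: the case $z_0\ge(a+t)/2$.} The pair $(a,z_0)$ is admissible, and $\cQ$ also has type $(a,z_0)$. Fix the squares of depth $z_0$ containing the four points. There are $\lessapprox\de^{-2F[z_0,t]}$ choices of $(x^2,y^2)$. Since $2z_0-a\ge t$, each choice fixes $\langle x^1-y^1,e\rangle$ up to $\lessapprox\de^t$, where $e$ is the direction $\theta^1$ of any one quadruple in these squares.

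Now $(z_0,t-z_0-\lambda)$ is a valley covered by (iii). So we may apply (G2) on $[z_0,t]$ with $\ell=\max\{u,t-z_0-\lambda\}$. The error $E$ vanishes if $t-z_0\le u$ and is at most $\lambda$ otherwise, so $E=O(\lambda(t-z_0))$. Hence
\[
S\le N(a,z_0)+4F[z_0,t]-(t-z_0)+\phi(z_0)-m_2+O(\lambda(t-z_0)).
\]
Since $m_1(a,z_0)\ge m_1$ and $m_2(a,z_0)=\phi(z_0)$, this gives \eqref{eq:descent} with $(a',t')=(a,z_0)$.

\smallskip
\emph{Step 3: the low frequency case.} Suppose that
\[
S\le N(a,t-\eta)+4F[t-\eta,t]-\eta.
\]
Since $m_i(a,t-\eta)\ge m_i$, we get \eqref{eq:descent} with $(a',t')=(a,t-\eta)$. So we may assume that $z_0<(a+t)/2$ and
\begin{equation}\label{eq:high}
N(a,t-\eta)+4F[t-\eta,t]<S+\eta.
\end{equation}

\smallskip
\emph{Step 4: a sequence of cells.} Put
\[
c_j=\frac{t-a}2-j\e,\qquad w_j=t-c_j,\qquad a_j=t-2c_j=a+2j\e.
\]
Let $J\ge1$ be the first index with $c_J<u+2\e$. For $0\le j<J$, let $b_j=\max\{z_j,a_{j+1}\}$, and let $z_{j+1}$ be the largest minimizer of $\phi$ on $[b_j,w_j]$. By induction these intervals are non-empty, and $a_j\le z_j\le w_j$. Define
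\[
V_j=(L',\Theta_{w_j-a},x_{z_j}),\qquad S_j=\bH(L,\Theta_{c_j})+\bH(L|V_j).
\]

Interchanging $L$ and $L'$ if necessary, we may assume that $\bH(L',\Theta_{c_0})\le\bH(L,\Theta_{c_0})$. Since $w_0-a=c_0$, the chain rule gives $S\le S_0+\bH(x_{z_0}|L',\Theta_{c_0})$. The pair $(z_0,z_0-\bar a-\lambda)$ is a valley covered by (iii). Applying (G1) on $[\bar a,z_0]$, and estimating $E$ as in Step 2, we get
\begin{equation}\label{eq:S0}
S\le S_0+\kappa(z_0-\bar a)+\phi(z_0)-m_1+O(\lambda(z_0-\bar a)).
\end{equation}
For $j<J$, the chain rule also gives
\begin{equation}\label{eq:four}
\begin{split}
S_j-S_{j+1}={}&\bH(x_{b_j}|V_j)+\bH(x_{z_{j+1}}|V_j,x_{b_j})\\
&+\bH(\Theta_{c_j}|L,\Theta_{c_{j+1}})+\bH(\Theta_{w_{j+1}-a}|V_j,x_{z_{j+1}}).
\end{split}
\end{equation}

The pair $(z_{j+1},z_{j+1}-b_j)$ is a valley. It is covered by (iii), because $z_{j+1}\le w_j$ and $z_{j+1}-b_j\le c_j-2\e$. By (G1), the second term in \eqref{eq:four} is therefore at most $\kappa(z_{j+1}-b_j)$.

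We claim that the last two terms add up to at most $2\e+2\eta$. We use Lemma \ref{lem:local} with $k=2$, $\sigma=\tau=0$ and
\[
(b,w,c)=(z_{j+1},w_j,c_{j+1}),
\]
which satisfy \eqref{eq:params}. By (i), $(V_j,x^1_b)$ determines $x^2_b$. So by \eqref{eq:cell-det} and \eqref{eq:high}, the claim will follow once we show that the nearly incident pairs form a set of type $(a,t-\eta)$.

Conditions (i) and (ii) follow from the definitions and \eqref{eq:cell-dir}. Let $(z,\ell)$ be a valley as in (iii). We first note that
\begin{equation}\label{eq:dichotomy}
\ell\le c\quad\text{or}\quad z\le b.
\end{equation}
Indeed, if $\ell>c_{j+1}$, then $z\le t-\e-\ell<w_j$ and $z-\ell<a_{j+1}\le b_j$. So either $z<b_j$, or $\phi\ge\phi(z)$ on $[b_j,z]$. In both cases $z\le z_{j+1}$.

Now take a nearly incident pair. Its $x$-part comes from a quadruple $Q_x\in\cQ$, and its $y$-part from a quadruple $Q_y\in\cQ$ with the same cell. By \eqref{eq:cell-dir}, its directions are within $\lessapprox\de^{w-a}\le\de^\ell$ of those of $Q_y$, and within $\lessapprox\de^c$ of those of $Q_x$. So $(y^i,\theta^i)$ is $(z,\ell)$-good, by comparison with $Q_y$. If $\ell\le c$, then $(x^i,\theta^i)$ is good by comparison with $Q_x$. If $z\le b$, then it is good by comparison with $Q_y$, because the cell fixes the square $x^i_z$. By \eqref{eq:dichotomy}, this proves (iii), and the claim follows.

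Let $j$ be the first index less than $J$ with $\bH(x_{b_j}|V_j)>0$, or $j=J$ if there is none. Summing \eqref{eq:four} and using \eqref{eq:S0}, we obtain
\begin{equation}\label{eq:Sj}
S\le S_j+(a_j-a)+\kappa(z_j-\bar a)+\phi(z_0)-m_1+O(\lambda(z_0-\bar a)).
\end{equation}
Here we used $2j\eta\le\eta/\e=\lambda^2\le\lambda(z_0-\bar a)$.

\smallskip
\emph{Step 5: the case $j=J$.} By (ii), $\bH(L,\Theta_{c_J})\le2F[u,t]+4\e$. Apply \eqref{eq:direct} with $b=z_J$ and $w=w_J$. We have $w_J-u\ge a_J$, and the two minima in \eqref{eq:direct} are at least $\phi(z_0)$ and $m_2$ respectively. Substituting in \eqref{eq:Sj} gives $S\le T(a,t)+O(\lambda)$.

\smallskip
\emph{Step 6: the case $j<J$.} Now $z_j<b_j=a_{j+1}$. For each value of $(L,\Theta_{c_j})$, choose a quadruple that realizes it. Consider the values $\wt L=(\wt x^1,\wt x^2)$ of $L$ that occur with the value of $V_j$ at this quadruple. There are $\approx\de^{-\bH(L|V_j)}$ of them. Since $\bH(x_{b_j}|V_j)>0$, only a negligible proportion satisfy $|x^1-\wt x^1|\le\de^{a_{j+1}}$. By dyadic pigeonholing, there are $a'\in[z_j,a_{j+1}]$ and $\gtrapprox\de^{-S_j}$ triples $(L,\Theta_{c_j},\wt L)$ with $|x^1-\wt x^1|\approx\de^{a'}$.

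Let $t'=2w_j-a'$. Then $t-2\e\le t'\le t$, and
\[
(t'-a')/2=w_j-a'\ge c_j-2\e\ge u,
\]
so $(a',t')$ is admissible. Seen from $y^i$, the points $x^i$ and $\wt x^i$ make an angle $\lessapprox\de^{w_j-a}$. Put $\rho_i=|x^i-y^i|-|\wt x^i-y^i|$. By the law of cosines and (i),
\[
0\le|x^i-\wt x^i|^2-\rho_i^2\lessapprox\de^{2w_j},\qquad|\rho_1-\rho_2|\lessapprox\de^t.
\]
Hence the two lengths $|x^i-\wt x^i|$ are $\approx\de^{a'}$, and they differ by $\lessapprox\de^{t'}$. Up to sign, the direction of $x^i-\wt x^i$ is within $\lessapprox\de^{w_j-a'}$ of those of $x^i-y^i$ and $\wt x^i-y^i$. So the quadruples $(x^1,x^2,\wt x^1,\wt x^2)$ inherit (ii) and (iii), and form a set of type $(a',t')$.

Each such quadruple comes from $\lessapprox\de^{-4\e}$ triples, so $S_j\le N(a',t')+O(\e)$. Substitute this in \eqref{eq:Sj}, and use
\[
a_j\le z_j\le a',\qquad m_1(a',t')\ge\phi(z_0),\qquad m_2(a',t')\ge m_2.
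\]
Since $\Delta\ge z_0-\bar a\ge\lambda$ and $\e=\lambda^2$, we obtain \eqref{eq:descent}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:full}]
By Lemma \ref{lem:descent} and induction on $\lfloor(t-a)/\eta\rfloor$,
\[
N(a,t)\le T(a,t)+C\lambda(1+t-a)
\]
for all admissible pairs, with $C$ independent of $\lambda$. Since $\phi\ge0$, in particular
\[
N(0,v)\le4F[u,v]-(v-u)+2C\lambda.
\]

Choose one element of $\Omega_0$ for each value of $(X_v,Y_v)$ that occurs in $\Omega_0$. This gives $\gtrapprox\de^{-2F[u,v]}$ pairs, on which $d_v$ takes $\lessapprox\de^{-\bH(d_v|X_u,Y_u)}$ values. The quadruples formed by two of these pairs with the same $d_v$ make up a set of type $(0,v)$. By the Cauchy--Schwarz inequality, its size is at least $4F[u,v]-\bH(d_v|X_u,Y_u)$. Letting $\lambda\to0$, we get $\bH(d_v|X_u,Y_u)\ge v-u$. The opposite inequality is trivial.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

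\subsection{Entropy of distances}

\begin{prop}\label{prop:entropy}
Every configuration satisfies
\[
\sup_{t\in(0,1]}\frac{\bH(d_t)}t\ge s\qquad\text{and}\qquad\bH(d_1)\ge\frac s{2-s}.
\]
If $s\le5/6$, then also $\sup_{t\in(0,1]}\bH(d_t|Y)/t\ge s$.
\end{prop}
\begin{proof}
Let $h(t)$ be $\bH(d_t)$ or $\bH(d_t|Y)$. In both cases $h$ is $1$-Lipschitz, $h(0)=0$, and $h[u,v]\ge\bH(d_v|X_u,Y)$. We check the hypotheses of Proposition \ref{prop:comb}.

By Lemma \ref{lem:linear}, $h[u,v]\ge\Pi(u,v)$ when $v\le2u$. Summing the first bound in \eqref{eq:proj2} over the intervals $[2^{-i-1}t,2^{-i}t]$ gives (a). If $u\in\cK$, then $2r(u)=2\kappa u+\phi(u)$. So the second line of \eqref{eq:proj}, applied on $[u,v]$, is at least
\[
s(v-u)+r(v)+r(x)-2r(u).
\]
This gives (b).

For $h(t)=\bH(d_t)$ we have $h[u,v]\ge\bH(d_v|X_u,Y_u)$, so Proposition \ref{prop:full} gives (c) with $R=\infty$. For $h(t)=\bH(d_t|Y)$ and $s\le5/6$, Proposition \ref{prop:pinned} gives (c) with $R=7/2\ge R_0$.
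\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:box}}

Let $0<s<\min\{\hdim A,1\}$, and let $\mu$ be an $s$-Frostman measure with compact support in $A$. It suffices to show that $\pdim\Delta(\supp\mu)\ge s$ and $\lbdim\Delta(\supp\mu)\ge s/(2-s)$. After a similarity, $\supp\mu\subset[0,1)^2$.

If $\mu$ gives positive mass to a line, then $\supp\mu$ meets that line in a set of Hausdorff dimension at least $s$. In this case $\hdim\Delta_y(\supp\mu)\ge s$ for every $y$. So we assume that lines have zero mass.

Suppose that $\pdim\Delta(\supp\mu)<s'<s$, and let $\nu$ be the image of $\mu\times\mu$ under the distance map. The upper local dimension of $\nu$ is less than $s'$ almost everywhere; see \cite[Proposition 2.3]{Fa97}. Hence the sets
\[
E_k=\big\{(x,y):\nu(B(|x-y|,\rho))\ge\rho^{s'}/k\text{ for all dyadic }\rho\le1\big\}
\]
have $\mu\times\mu$ measure tending to $1$. The distances of the pairs in $E_k$ can be covered by $O(k\rho^{-s'})$ intervals of length $\rho$. So the configuration given by Proposition \ref{prop:config} satisfies $\bH(d_t)\le s't$ for all $t$. This contradicts Proposition \ref{prop:entropy}, and proves Theorem \ref{thm:main}.

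Now suppose that $\lbdim\Delta(\supp\mu)<s'$. Apply Proposition \ref{prop:config} with $E_k=(\supp\mu)^2$. We may choose $\de_n$ as small as we like, and within a factor $2^n$ of a scale $\rho$ at which $\Delta(\supp\mu)$ has covering number at most $\rho^{-s'}$. Then $\bH(d_1)\le s'$, so $s'\ge s/(2-s)$ by Proposition \ref{prop:entropy}. This proves Theorem \ref{thm:box}. \qed

\subsection{Proof of Theorem \ref{thm:pinned}}

A measure $\mu$ as in the statement exists by Frostman's lemma. As above, we may assume that it is supported in $[0,1)^2$ and gives zero mass to lines. Fix $s'\in(0,s)$, let $\nu_y$ be the image of $\mu$ under $x\mapsto|x-y|$, and put
\[
E_k=\big\{(x,y):\nu_y(B(|x-y|,\rho))\ge\rho^{s'}/k\text{ for all dyadic }\rho\le1\big\}.
\]
Let $B$ be the Borel set of those $y$ for which $(x,y)\in\bigcup_kE_k$ for $\mu$-almost all $x$. It contains every $y$ with $\pdim\Delta_y(A)<s'$, so it is enough to show that $\mu(B)=0$.

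Suppose not, and apply Proposition \ref{prop:config} to the normalized restriction $\mu_B$ and the sets $E_k$. By Fubini's theorem, there is a point $y$ such that $\{x:(x,y)\in\Omega\}$ has $\mu_B$-mass $\gtrapprox1$. This set meets $\gtrapprox\de^{-F(1)}$ squares of side $\de$. We may assume that each of these squares occurs with the square of $y$, after removing from $\Omega$ its null intersections with products of $\de$-squares.

Since $\Omega\subset E_k$, the distances from $y$ to this set meet $\lessapprox\de^{-s't}$ intervals of depth $t$. So some value of $(Y,d_t)$ occurs with $\gtrapprox\de^{s't-F(1)}$ values of $X$. By uniformity, $\bH(X|Y,d_t)\ge F(1)-s't$. That is, $\bH(d_t|Y)\le s't$ for all $t$, which contradicts Proposition \ref{prop:entropy}. \qed

\begin{thebibliography}{99}

\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.

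\bibitem{CCLLMS} P. Cholak, M. Cs\"ornyei, N. Lutz, P. Lutz, E. Mayordomo and D. M. Stull, \emph{Algorithmic information bounds for distances and orthogonal projections}, arXiv:2509.05211.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{Fa82} K. J. Falconer, \emph{Hausdorff dimension and the exceptional set of projections}, Mathematika 29 (1982), 109--115.

\bibitem{Fa85} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika 32 (1985), 206--212.

\bibitem{Fa97} K. J. Falconer, \emph{Techniques in fractal geometry}, Wiley, 1997.

\bibitem{FS23} J. B. Fiedler and D. M. Stull, \emph{Dimension of pinned distance sets for semi-regular sets}, arXiv:2309.11701.

\bibitem{FS24} J. B. Fiedler and D. M. Stull, \emph{Pinned distances of planar sets with low dimension}, arXiv:2408.00889.

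\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H os distinct distances problem in the plane}, Ann. of Math. 181 (2015), 155--190.

\bibitem{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. 29 (2019), 1844--1863.

\bibitem{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.

\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019), 1886--1948.

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, 2026, github.com/openai/math.

\bibitem{Or} T. Orponen, \emph{On the distance sets of Ahlfors--David regular sets}, Adv. Math. 307 (2017), 1029--1045.

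\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem{OSW} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. 34 (2024), 164--201.

\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{Sh} P. Shmerkin, \emph{Improved bounds for the dimensions of planar distance sets}, arXiv:1811.03379.

\bibitem{SW} P. Shmerkin and H. Wang, \emph{On the distance sets spanned by sets of dimension $d/2$ in $\R^d$}, Geom. Funct. Anal. 35 (2025).

\end{thebibliography}

\end{document}
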